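\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\title{Convex $4$-polytopes with many facets are locally cyclic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
The facets of a cyclic $4$-polytope are arranged like the squares of a grid. Squeezed and relative squeezed $3$-balls are pieces of this grid, and retriangulating such pieces yields far more spheres than there are polytopes. We show that a polytope cannot depart from the grid on a quadratic scale. Our main theorem is that a convex $4$-polytope with $n$ vertices has only $o(n^2)$ pairwise edge-disjoint $2$-faces. It follows that all but $o(n^2)$ facets of a simplicial $4$-polytope have the same neighborhood as a typical facet of the cyclic polytope. It also follows that every $4$-polytope has $o(n^2)$ facets that are not simplices. This proves a conjecture of Erickson that Nevo, Santos, and Wilson refuted for spheres and left open for polytopes.
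\end{abstract}

\section{Introduction}

Kalai \cite{Kal} cut squeezed balls out of the boundary of a cyclic polytope in order to show that simplicial spheres vastly outnumber simplicial polytopes. Novik and Zheng \cite{NZ} used differences of two such balls, called relative squeezed balls, to construct many neighborly spheres. All of these balls and their boundaries are shellable, by work of Kalai \cite{Kal}, Lee \cite{Lee}, and Grisales G\'omez \cite{GG}. What separates these families from polytopes is a count: in fixed dimension there are only $2^{O(n\log n)}$ combinatorial types of polytopes with $n$ vertices \cite{GP,Alon}. The count does not say what structure the polytopes have that the other spheres lack.

For $3$-spheres the question has a concrete form. Apart from $O(n)$ exceptions, the facets of the cyclic polytope $C_4(n)$ are the sets $\{i,i+1,j,j+1\}$. They fit together like the squares of a grid, and the thinnest relative squeezed balls are staircases in this grid. By refilling linearly many diagonal bands, Nevo, Santos, and Wilson \cite{NSW} obtained $2^{\Omega(n^2)}$ simplicial $3$-spheres, as well as polyhedral $3$-spheres with $\Omega(n^2)$ non-simplicial facets. This refuted one half of a conjecture of Erickson (see \cite{EriWeb} and \cite[Section 1]{NSW}), which asserts that neither $3$-spheres nor $4$-polytopes can have $\Omega(n^2)$ non-simplicial facets. They left the polytopal half open. Improving on the $\Omega(n\log n)$ bound of Joswig and Ziegler \cite{JZ}, they constructed $4$-polytopes with $\Omega(n^{3/2})$ non-simplicial facets. They also constructed simplicial $4$-polytopes with $\Omega(n^{3/2})$ edges of degree three, answering a question of Ziegler. To our knowledge, no upper bound better than the trivial $O(n^2)$ was known for either quantity.

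These questions ask how much freedom a polytope has when its size is of the largest possible order. In odd dimensions, Erickson \cite{Eri} showed that non-simplicial facets can be as numerous as the Upper Bound Theorem allows, up to a constant factor, and he derived lower bounds for convex hull algorithms from this. In dimension four there is also room for variety, since there are $2^{\Omega(n\log n)}$ neighborly $4$-polytopes \cite{Pad}. We show that all of them nevertheless look alike almost everywhere. Throughout, $o(n^2)$ denotes a bound that does not depend on the polytope.

\begin{theorem}\label{thm:main}
Every family of pairwise edge-disjoint $2$-faces of a convex $4$-polytope with $n$ vertices has $o(n^2)$ members.
\end{theorem}

Call a facet $\sigma$ of a simplicial $3$-sphere \emph{$R$-flat} if there are distinct vertices $a_{-R},\dots,a_{R+1}$ and $b_{-R},\dots,b_{R+1}$ such that all the sets
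\[
\sigma_{ij}=\{a_i,a_{i+1},b_j,b_{j+1}\},\qquad |i|,|j|\le R,
\]
are facets and $\sigma=\sigma_{00}$. For fixed $R$, all but $O(n)$ facets of $C_4(n)$ are $R$-flat.

\begin{theorem}\label{thm:local}
In a simplicial $4$-polytope with $n$ vertices, all but $o(n^2)$ edges lie in exactly four facets. For every fixed $R$, all but $o(n^2)$ facets are $R$-flat.
\end{theorem}

Dually, a simple $4$-polytope with $n$ facets has $o(n^2)$ two-dimensional faces that are not quadrilaterals.

\begin{theorem}[Erickson's conjecture]\label{thm:erickson}
A convex $4$-polytope with $n$ vertices has $o(n^2)$ facets that are not simplices.
\end{theorem}

The idea of the proof is as follows. A counterexample to Theorem \ref{thm:main} would provide a random triangle $\{a,b,c\}$ whose vertices behave as if they were pairwise independent. Near each of these vertices, the vertices of the polytope line up along a curve, and any two of the curves span a grid. The point $a$ sees a staircase in the grid spanned by the other two curves, and this staircase either rises or falls. Convexity imposes a relation between any two of the three slopes, and the three relations are incompatible. The proof uses compactness and gives no explicit rate.

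The paper is organized as follows. Section \ref{sec:prelim} collects the geometric tools. In Section \ref{sec:limit} we pass to a limit of counterexamples and describe how to sample from it. In Section \ref{sec:triangles} we prove Theorem \ref{thm:main}. In Section \ref{sec:local} we deduce Theorems \ref{thm:local} and \ref{thm:erickson} and give applications to surfaces and to relative squeezed balls. Three technical statements are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Gru,Zie} for background on polytopes.

\subsection{Polytopes and Radon partitions}

The \emph{degree} of an edge of a simplicial $3$-sphere is the number of facets containing it. The face numbers of such a sphere satisfy $f_3=f_1-f_0$ and $f_2=2f_3$. By pulling and then perturbing the vertices of a $4$-polytope $P$, one obtains a simplicial polytope $P'$ with vertices in general position whose boundary is isomorphic to a triangulation of $\partial P$ without new vertices \cite[Section 5.2]{Gru}.

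We regard points of $\R^4$ as vectors in $\R^5$ with last coordinate $1$. For points in general position, $[x_1,\dots,x_5]\in\{\pm1\}$ denotes the sign of their determinant. Six such points satisfy a unique linear dependence up to scaling. The signs of its coefficients divide them into the two \emph{parts} of their \emph{Radon partition}. We use three standard facts.
\begin{itemize}
\item[(R1)] The hyperplane through four of the six points separates the other two if and only if those two lie in the same part.
\item[(R2)] The parts are $\{x_1,x_3,x_5\}$ and $\{x_2,x_4,x_6\}$ if and only if the six signs $[x_1,\dots,\widehat{x_i},\dots,x_6]$ are equal.
\item[(R3)] If the six points are vertices of a polytope, then neither part is the vertex set of a face.
\end{itemize}
All the notions defined in the next two subsections depend only on the signs $[x_1,\dots,x_5]$.

\subsection{Views and arcs}

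The \emph{view from} two points $u,u'$ is the three-dimensional space $\R^5/\langle u,u'\rangle$. A set $X$ of further points is \emph{convex} in this view if its images generate distinct extreme rays of a pointed cone. Equivalently, for any four points of $X$, each part of their Radon partition with $u$ and $u'$ contains two of the four. We then think of $X$ as the cyclically ordered vertex set of a convex polygon. A triple $x,x',x''$ is \emph{counterclockwise} if $[x,x',x'',u,u']=+1$.

Two points $x,y\in X$ cut the cyclic order into two \emph{arcs}. For such an arc $I$, let $\ell_I$ be a linear form that vanishes at $u,u',x,y$, is negative at the other points of $X$ on $I$, and is positive at the points of $X$ off $I$. A point $z$ \emph{sees} $I$ if $\ell_I(z)<0$. The \emph{gaps} of a subset $N\subseteq X$ are the arcs between cyclically consecutive points of $N$. The following elementary lemma is proved in the Appendix.

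\begin{lemma}\label{lem:arcs}
Let $X$ be convex in a view, and let $z$ be a further point.
\begin{enumerate}
\item[(a)] If four arcs with disjoint interiors are listed in cyclic order, then $z$ does not see exactly the first and the third.
\item[(b)] Let $I_1,I_2,I_3$ be consecutive arcs with four distinct endpoints and disjoint interiors. If $z$ sees all three, then it sees every subarc of $I_2$. If it sees none of the three, then it sees no subarc of $I_2$.
\item[(c)] If $X\cup\{z\}$ is convex, then $z$ sees an arc if and only if it lies on that arc.
\end{enumerate}
\end{lemma}

\subsection{Grids}

\begin{definition}
Two disjoint linearly ordered sets $X,Y$, each with at least three points, form a \emph{grid with sign $\eps\in\{\pm1\}$} if
\[
[x,x',x'',y,y']=[x,x',y,y',y'']=\eps
\]
for all $x<x'<x''$ in $X$ and all $y<y'<y''$ in $Y$.
\end{definition}

Two disjoint arcs of the moment curve are the basic example. The definition, including the sign, is symmetric in $X$ and $Y$, because $[x,x',y,y',y'']=[y,y',y'',x,x']$. Reversing one of the orders gives a grid with the opposite sign.

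In the view from $y<y'$, the set $X$ is convex, and its increasing order is counterclockwise exactly when $\eps=+1$. We regard intervals of $X$ as arcs in this view. The form $\eps\det(x,x',y,y',\cdot)$ is positive on $X\setminus[x,x']$ and on $Y\setminus[y,y']$. Hence $z$ sees $[x,x']$ in the view from $y,y'$ if and only if it sees $[y,y']$ in the view from $x,x'$. In this case we say that $z$ \emph{sees the cell} $[x,x']\times[y,y']$.

\begin{lemma}\label{lem:nine}
Let $\{a,b,c\}$ be a $2$-face of a $4$-polytope with vertices in general position. Suppose that $p_0<p_1<b<p_2<p_3$ and $q_0<q_1<c<q_2<q_3$ are vertices other than $a$ that form a grid. Then $a$ sees one of the nine cells $[p_i,p_{i+1}]\times[q_j,q_{j+1}]$, where $0\le i,j\le2$.
\end{lemma}

\begin{proof}
Suppose that it sees none of them. By Lemma \ref{lem:arcs}(b), applied in the views from $q_j,q_{j+1}$, it sees none of the cells $[p_1,b]\times[q_j,q_{j+1}]$ and $[b,p_2]\times[q_j,q_{j+1}]$. Applying the lemma again, it sees none of the four cells obtained by multiplying $[p_1,b]$ or $[b,p_2]$ by $[q_1,c]$ or $[c,q_2]$.

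By (R2), the points $p_1,q_1,p_2,q_2$ form a convex quadrilateral in the view from $b,c$, and these four cells are its edges. Thus $a$ is a positive combination of the four points modulo $b$ and $c$. This is impossible, since some linear form vanishes at $a,b,c$ and is positive at all other vertices.
\end{proof}

\subsection{Partitions crossed by few hyperplanes}

We need the following weak form of Matou\v sek's partition theorem.

\begin{theorem}[\cite{Mat}]\label{thm:partition}
For every $t\ge1$ there is an integer $r_t$ with the following property. Every sufficiently large set of $n$ points in general position in $\R^4$ can be partitioned into at most $r_t$ classes so that, for each hyperplane, the classes with points on both of its open sides contain at most $n/t$ points altogether.
\end{theorem}

\section{A limit of counterexamples}\label{sec:limit}

In this section and the next we assume that Theorem \ref{thm:main} is false. We first replace a sequence of counterexamples by a single measurable object. We then sample points from it at several scales and record the properties of the sample.

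\subsection{The limit}

Passing from $P$ to $P'$ and choosing one triangle in each of the given $2$-faces, we obtain $\delta>0$ and, for infinitely many $n$, a simplicial $4$-polytope $P_n$ with $n$ vertices in general position and at least $\delta n^2$ pairwise edge-disjoint triangles.

The next proposition is proved in the Appendix. It is a compactness statement of a familiar kind. Compare the limits of order types in \cite{GHJSV}, the limits of graphs of bounded VC-dimension in \cite{LS}, and the semialgebraic regularity lemma in \cite{FGLNP}.

\begin{proposition}\label{prop:limit}
There are a measurable function $\chi:[0,1]^5\to\{\pm1\}$, a random point $(a,b,c)\in[0,1]^3$ whose law is invariant under permutations of the coordinates, a constant $D$, and a sequence $\eta(s)\to0$ with the following properties.
\begin{enumerate}
\item[(L1)] For every $m$ and almost every $(x_1,\dots,x_m)\in[0,1]^m$, the values of $\chi$ on these points are the signs of $m$ points in general and convex position in $\R^4$.
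\item[(L2)] For almost every $w\in[0,1]^4$, the dyadic intervals of length $2^{-s}$ on which $\chi(w,\cdot)$ is not almost everywhere constant have total length at most $\eta(s)$.
\item[(L3)] The pair $(a,b)$ has a density $g\le D$. Almost surely, $\{a,b\}$ is not a part of the Radon partition of $a$, $b$, and four independent uniform points.
\item[(L4)] Let $p_0,\dots,p_3,q_0,\dots,q_3$ be independent uniform points. Almost surely, if $p_0,p_1,b,p_2,p_3$ and $q_0,q_1,c,q_2,q_3$ form a grid in these orders, then $a$ sees one of the nine cells in Lemma \ref{lem:nine}.
\end{enumerate}
\end{proposition}

Here and below, geometric language is interpreted through $\chi$. We call $a,b,c$ the \emph{base points}. By symmetry, every statement about them remains true when their roles are permuted, and we use this without comment.

\subsection{Samples}

\begin{definition}
Fix integers $0<s_1<\dots<s_L<s_*$. A \emph{twin of level $i$} of a base point is a uniform random point in the dyadic interval of length $2^{-s_i}$ that contains the base point. The \emph{companion} of a twin is a uniform random point in the dyadic interval of length $2^{-s_*}$ that contains the twin. A twin and its companion form a \emph{thin pair}, and both are said to have the level of the twin. Base points have level $\infty$.

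A \emph{sample} consists of the base points, a prescribed number (at least two) of twins of each level for each base point, and their companions, all drawn with independent randomness. The \emph{family} $F_c$ consists of $c$, its twins, and their companions. We write $F_c^{\le i}$ and $F_c^{>i}$ for its points of level at most $i$ and greater than $i$.
\end{definition}

If one base point is left out, the remaining sample points have an absolutely continuous joint law. By (L1) we may treat them as points in general and convex position. Every geometric argument below takes place in such a configuration, and we never use a sign that involves all three base points.

The \emph{limit probability} of an event is
\[
\limsup_{s_1\to\infty}\ \cdots\ \limsup_{s_L\to\infty}\ \limsup_{s_*\to\infty}\ \Pr(\text{event}),
\]
with the numbers of twins held fixed. An event holds \emph{typically} if its complement has limit probability $0$. Adjoining further levels or twins does not change the limit probability of an event that does not involve them. We may therefore enlarge the sample in the course of a proof.

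The next lemma is also proved in the Appendix.

\begin{lemma}\label{lem:sample}
The following statements hold typically.
\begin{enumerate}
\item[(S1)] No pair of points from two different families is a part of the Radon partition of six sample points.
\item[(S2)] For $i\ge0$, no hyperplane spanned by points of $F_a\cup F_b^{\le i}\cup F_c^{\le i}$ separates two points of $F_c^{>i}$.
\item[(S3)] No hyperplane spanned by other sample points separates a thin pair.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(S4)] Consider the joint law of $c$, its twins of level $i$, and $F_a\cup F_b^{\le i-1}$. As $s_i\to\infty$ with the earlier levels fixed, its total variation distance from a law invariant under permuting $c$ and these twins tends to $0$, uniformly in the later levels.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:convex}
Typically, for every $i\ge0$ the set $F_a\cup F_b^{\le i}$ is convex in the view from any two points of $F_c^{>i}$. Typically, $F_a\cup F_b$ is convex in the view from any thin pair of $F_c$.
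\end{lemma}

\begin{proof}
Let $q,q'$ be the two points of $F_c$, and take four points of the set in question. By (S2) or (S3), their hyperplane does not separate $q$ from $q'$. By (R1), $q$ and $q'$ lie in different parts of the Radon partition. Convex position and (S1) force each part to contain at least two of the four points.
\end{proof}

The next lemma says that a base point is unlikely to lie near the place where an independent observer stops seeing the polygon formed by its twins.

\begin{lemma}\label{lem:gaps}
Let $N$ be the set of the $k$ twins of $c$ of level $i$. Fix three members $u,u',z$ of $F_a\cup F_b^{\le i-1}$, with $u$ and $u'$ in the same family. Outside an event of limit probability at most $12/k$, the following hold in the view from $u,u'$. The family $F_c$ is convex, the set $F_c^{>i}$ lies in a single gap of $N$, and $z$ sees all or none of the five consecutive gaps centered at that gap.
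\end{lemma}

\begin{proof}
We may assume $k>12$. Convexity follows from Lemma \ref{lem:convex} with $i=0$. By (S2), no hyperplane through $u,u'$ and two points of $N$ separates two points of $F_c^{>i}$. This gives the second assertion.

Consider the polygon $N\cup\{c\}$. Call a vertex $y$ \emph{critical} if $z$ sees some but not all of the five gaps centered at $y$ that are formed by the other $k$ vertices. By Lemma \ref{lem:arcs}(a), there are at most two vertices at which a seen edge meets an unseen edge. At most ten vertices lie within distance two of these.

Let $y$ be any other critical vertex. Then $z$ sees all or none of the six edges nearest to $y$, and the gap containing $y$ behaves in the opposite way. This means that $z$ or $-z$ lies in the open cone spanned by $y$ and its two neighbors. These cones are disjoint for nonadjacent vertices and all lie in one pointed cone, so there are at most two such $y$. Hence at most $12$ of the $k+1$ vertices are critical. By (S4), the limit probability that $c$ is critical is at most $12/k$.
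\end{proof}

\section{Edge-disjoint triangles}\label{sec:triangles}

The proof of Theorem \ref{thm:main} has three steps. We first show that any two families form a grid. We then locate each base point relative to the grid formed by the other two families, and deduce that each family is ordered in the same way in both of its grids. Finally, we define three slopes and compare them.

\subsection{Any two families form a grid}

\begin{lemma}\label{lem:middle}
Typically, for all triples $X\subseteq F_b$ and $Y\subseteq F_c$, each part of the Radon partition of $X\cup Y$ consists of two points of one triple and one point of the other.
\end{lemma}

\begin{proof}
By (S2), a hyperplane through $X$ and a fourth point of $F_b$ has all of $F_c$ on one side. Therefore $Y$ meets both parts. By symmetry, so does $X$. By (S1), neither part consists of just one point from each triple.
\end{proof}

We call the point of $Y$ that is separated from the other two the \emph{middle point of $Y$ with respect to $X$}, and similarly for $X$. The proof shows that $F_c$ lies in an open half-plane of $\R^5/\langle X\rangle$. It is therefore linearly ordered by angle, and the middle point of $Y$ is the one that lies between the other two.

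\begin{lemma}\label{lem:criterion}
Assume the conclusion of Lemma \ref{lem:middle} for all pairs of families. Let $Y=\{q_1,q_2,q_3\}\subseteq F_c$, and let $F$ be one of the other two families. Let $N$ be a set of at least four further points such that $N\cup F$ is convex in the view from $q_1,q_2$, with $F$ in a single gap $G$ of $N$. Suppose that $q_3$ sees all or none of $G$ and the two adjacent gaps. Then, for every triple $X\subseteq F$, the point $q_3$ is the middle point of $Y$ with respect to $X$ if and only if $q_3$ sees $G$.
\end{lemma}

\begin{proof}
Choose $p\in X$ that is not the middle point of $X$ and does not lie between the other two points of $X$ along $G$. Let $I$ be the subarc of $G$ joining those two points, so that $\ell_I(p)>0$. By (R1), $q_3$ sees $I$ if and only if $q_3$ and $p$ lie in the same part. Since $p$ is not a middle point, this happens if and only if $q_3$ is one. By Lemma \ref{lem:arcs}(b), $q_3$ sees $I$ if and only if it sees $G$.
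\end{proof}

\begin{proposition}\label{prop:grid}
Typically, $F_b$ and $F_c$ can be ordered so that they form a grid.
\end{proposition}

\begin{proof}
Adjoin a new level before all the others, with $k$ twins. We keep the notation $F_b,F_c$ for the original families, and let $N$ be the set of new twins of $b$. By Lemma \ref{lem:gaps}, outside an event of limit probability $O(1/k)$ the hypotheses of Lemma \ref{lem:criterion} hold with $F=F_b$ for every ordered triple in $F_c$. The implied constant depends only on the size of the original sample. Since $k$ is arbitrary, the middle point of a triple in $F_c$ is typically independent of $X\subseteq F_b$. It is thus the middle point in one linear order on $F_c$. The same argument gives a linear order on $F_b$.

For $p_1<p_2<p_3$ in $F_b$ and $q_1<q_2<q_3$ in $F_c$, the parts of the Radon partition are now $\{p_1,p_3,q_2\}$ and $\{p_2,q_1,q_3\}$. By (R2), the six signs obtained by omitting one point are equal. Any two $5$-sets with at least two points in each family are linked by a chain of such $6$-sets. Hence all the signs in the definition of a grid agree.
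\end{proof}

The two orders are unique up to reversal. If $q<x<q'$ in $F_c$, then the hyperplane through $x$ and three points of $F_b$ separates $q$ from $q'$. Together with (S2) and (S3), this shows that typically
\begin{equation}\label{eq:nested}
\text{each $F_c^{>i}$ is an interval, and the two points of a thin pair are adjacent.}
\end{equation}
Suppose that $c$ has $k$ twins of a given level. By (S4), outside an event of limit probability at most $4/k$,
\begin{equation}\label{eq:sides}
\text{at least two of these twins lie on each side of $c$.}
\end{equation}

\subsection{Locating the third base point}

The next lemma is the only place where we use (L4), which records that $a,b,c$ span a face.

\begin{lemma}\label{lem:locate}
Typically the following holds in the grid formed by $F_b$ and $F_c$. Let $p_0<p_1<b<p_2<p_3$, with $p_0,\dots,p_3\in F_b^{\le i}$, and let $q<q'$ be points of $F_c^{>i}$. Then $a$ sees one of the three cells $[p_l,p_{l+1}]\times[q,q']$.
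\end{lemma}

\begin{proof}
Adjoin a new level with $k$ twins immediately after level $i$, and let $N$ be the set of new twins of $c$. Outside an event of limit probability $O(1/k)$, property \eqref{eq:sides} holds for $N$, and the conclusion of Lemma \ref{lem:gaps} holds for $z=a$ and all $u,u'\in F_b^{\le i}$.

Let $q_0<q_1<c<q_2<q_3$ be the two nearest points of $N$ on each side of $c$. By (L4), $a$ sees a cell $[p_l,p_{l+1}]\times[q_j,q_{j+1}]$. Thus, in the view from $p_l,p_{l+1}$, it sees one of the five gaps centered at $[q_1,q_2]$, and so it sees all five. By \eqref{eq:nested}, $[q,q']$ is a subarc of $[q_1,q_2]$. Lemma \ref{lem:arcs}(b) shows that $a$ sees it. Now let $k\to\infty$.
\end{proof}

\begin{lemma}\label{lem:consistent}
Typically, the orders on $F_c$ in its grids with $F_a$ and with $F_b$ agree up to reversal.
\end{lemma}

\begin{proof}
Adjoin a new level before all the others, with $k$ twins, and let $N$ be the set of new twins of $a$. Fix $q_1,q_2,q_3\in F_c$, and work in the view from $q_1,q_2$. Outside an event of limit probability $O(1/k)$, property \eqref{eq:sides} holds for $N$, the original family $F_a$ lies in one gap $G$ of $N$, and $q_3$ sees all or none of the five gaps centered at $G$.

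By Lemma \ref{lem:convex}, the set $N\cup F_b$ is convex, and by (S2) the original family $F_b$ lies in a single gap $G'$ of $N$. Apply Lemma \ref{lem:locate} with $a$ and $b$ exchanged, taking for $p_0,\dots,p_3$ the two nearest points of $N$ on each side of $a$. It shows that $b$ sees $G$ or one of the two adjacent gaps. By Lemma \ref{lem:arcs}(c), $G'$ is one of these three gaps.

Lemma \ref{lem:criterion} now applies to both $F_a$ and $F_b$, and $q_3$ sees $G$ if and only if it sees $G'$. Hence $q_3$ lies between $q_1$ and $q_2$ in one order if and only if it does so in the other. Now let $k\to\infty$.
\end{proof}

\subsection{The three slopes}

Take $L=7$, with a large number of twins at each level. Choosing $s_1,\dots,s_7,s_*$ sufficiently large in turn, we find a sample for which all the typical statements above hold and for which \eqref{eq:sides} holds for every base point and every level. Fix such a sample. By Lemma \ref{lem:consistent}, we may fix one order on each family so that any two families form a grid. Denote the signs of these grids by $\eps_{ab}$, $\eps_{bc}$, and $\eps_{ca}$.

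Let $c_i^-$ and $c_i^+$ be the ends of the interval $F_c^{>i-1}$. By \eqref{eq:nested} and \eqref{eq:sides},
\[
c_1^-<c_2^-<\dots<c_7^-<c<c_7^+<\dots<c_2^+<c_1^+,
\]
and the interval $[c_i^-,c_i^+]$ begins and ends with a thin pair of level $i$. Let $\hat c_i$ be the thin pair containing $c_i^+$, which we also regard as an interval. We use the same notation in $F_a$ and $F_b$.

\begin{lemma}\label{lem:windows}
In the view from $\hat c_j$, the point $a$ lies on the arc $[b_i^-,b_i^+]$ if $i<j$, and it does not lie on this arc if $i>j$.
\end{lemma}

\begin{proof}
The set $F_a\cup F_b$ is convex in this view by Lemma \ref{lem:convex}. If $i<j$, apply Lemma \ref{lem:locate} to the two thin pairs at the ends of $[b_i^-,b_i^+]$, and then apply Lemma \ref{lem:arcs}(c). If $i>j$ and $a$ lay on the arc, then the hyperplane through $a$, $b_1^+$, and $\hat c_j$ would separate $b_i^-$ from $b_i^+$. This contradicts (S2).
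\end{proof}

In particular, in the view from $\hat c_4$, the point $a$ lies on exactly one of the arcs $[b_5^+,b_3^+]$ and $[b_3^-,b_5^-]$. Set $\rho(a,c)=+1$ in the first case and $\rho(a,c)=-1$ in the second. Define $\rho$ in the same way for every ordered pair of base points.

Informally, $\rho(a,c)$ and $\rho(a,b)$ both measure the slope of the staircase that $a$ sees in the grid formed by $F_b$ and $F_c$. One measurement uses a thin column and the other a thin row.

\begin{lemma}\label{lem:slope}
We have $\rho(a,b)=\rho(a,c)$.
\end{lemma}

\begin{proof}
By symmetry it suffices to exclude the case $\rho(a,c)=+1$ and $\rho(a,b)=-1$. Let $J=[c_3^-,c_5^-]$, and let $I$ be the interval from $b_6^+$ to the smaller point of $\hat b_2$. We use Lemma \ref{lem:arcs}(c) to pass between lying on an arc in the view from a thin pair and seeing the corresponding cell.

Since $\rho(a,b)=-1$, the point $a$ sees $\hat b_4\times J$. By Lemma \ref{lem:windows}, it lies on $[c_5^-,c_5^+]$ in the view from $\hat b_6$, and off $[c_3^-,c_3^+]$ in the view from $\hat b_2$. So it sees neither $\hat b_6\times J$ nor $\hat b_2\times J$. The arcs $\hat b_6$, $I$, $\hat b_2$ are consecutive, and $\hat b_4$ is a subarc of $I$. By Lemma \ref{lem:arcs}(b), $a$ must see $I\times J$.

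Since $\rho(a,c)=+1$ and $[b_5^+,b_3^+]\subseteq I$, the point $a$ also sees $I\times\hat c_4$. By Lemma \ref{lem:windows}, it lies on $[b_6^-,b_6^+]$ in the view from $\hat c_7$, and off $[b_2^-,b_2^+]$ in the view from $\hat c_1$. So it sees neither $I\times\hat c_7$ nor $I\times\hat c_1$.

In the view from the endpoints of $I$, the arcs $J,\hat c_7,\hat c_4,\hat c_1$ occur in this order, and $a$ sees exactly the first and the third. This contradicts Lemma \ref{lem:arcs}(a).
\end{proof}

Write $\rho_a$ for the common value in Lemma \ref{lem:slope}, and define $\rho_b$ and $\rho_c$ similarly.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the convex polygon $F_a\cup F_b$ in the view from $\hat c_4$, with the two points of $\hat c_4$ taken in increasing order. The point $b_1^+$ is not on the arc $[b_3^-,b_3^+]$. It is not on $[a_3^-,a_3^+]$ either, since otherwise the hyperplane through $b_1^+$, $a_1^+$, and $\hat c_4$ would separate $a_3^-$ from $a_3^+$, contrary to (S2). List the vertices of the polygon counterclockwise, starting from $b_1^+$. Both arcs are intervals in this list, and by Lemma \ref{lem:windows} both contain $a$ and $b$.

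Along $[b_3^-,b_3^+]$, the list follows the order of $F_b$ if $\eps_{bc}=+1$ and the reverse order otherwise. Therefore $a$ comes after $b$ if and only if $\rho_a\eps_{bc}=+1$. In the same way, $b$ comes after $a$ if and only if $\rho_b\eps_{ca}=+1$. Hence
\[
\rho_a\eps_{bc}=-\rho_b\eps_{ca}.
\]
Using the views from $\hat a_4$ and $\hat b_4$ as well, we find that the three signs
\[
\rho_a\eps_{bc},\qquad \rho_b\eps_{ca},\qquad \rho_c\eps_{ab}
\]
are pairwise opposite. This is impossible, and the theorem follows.
\end{proof}

\section{Local structure of $4$-polytopes}\label{sec:local}

The remaining arguments are combinatorial, apart from one elementary observation about facets. Theorem \ref{thm:local} follows from Theorem \ref{thm:main} and the next proposition.

\begin{proposition}\label{prop:local}
Let $\Delta$ be a simplicial $3$-sphere with at most $\nu$ pairwise edge-disjoint triangles. Then $O(\nu)$ edges of $\Delta$ have degree different from four, and for fixed $R\ge1$ all but $O(\nu)$ facets are $R$-flat.
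\end{proposition}

\begin{proof}
Choose a maximal family of edge-disjoint triangles. Call their $s\le3\nu$ edges \emph{short} and all other edges \emph{long}. Every triangle contains a short edge.

The link of a vertex is planar, so a vertex on $d$ short edges lies in at most $3d$ triangles having two short edges at that vertex. Hence at most $6s$ triangles have more than one short edge. Call a facet \emph{plain} if it contains no such triangle. At most $12s$ facets are not plain, and a plain facet has exactly two short edges, which are disjoint.

Suppose that a long edge $uv$ lies only in plain facets. Then the vertices of its link are joined by short edges to $u$ and to $v$ alternately, so its degree is even. Consequently, at most $72s$ long edges have degree three. If $\lambda$ is the number of long edges, then
\[
\sum_{e\text{ long}}\deg e\le 4f_3+24s\le4(\lambda+s)+24s.
\]
It follows that
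\[
\sum_{e\text{ long}}|\deg e-4|\le 28s+2\cdot72s=172s.
\]
This proves the first assertion. It also shows that $O(s)$ facets contain a long edge of degree different from four.

Call a facet \emph{regular} if it is plain, its long edges have degree four, and its short edges have degree at least $2R+2$. All but $O(s)$ facets are regular. The facet--ridge graph is $4$-regular, so for all but $O(s)$ facets $\sigma$, every facet within distance $2R$ of $\sigma$ is regular. We claim that such a facet $\sigma$ is $R$-flat.

Let $a_0a_1$ and $b_0b_1$ be the short edges of $\sigma$. Extend them to paths $a_{-R},\dots,a_{R+1}$ in the link of $b_0b_1$ and $b_{-R},\dots,b_{R+1}$ in the link of $a_0a_1$. The sets $\sigma_{i0}$ and $\sigma_{0j}$ are plain facets, so all edges of these two paths are short. Let $1\le i,j\le R$, and suppose by induction that $\sigma_{i-1,j-1}$, $\sigma_{i,j-1}$, and $\sigma_{i-1,j}$ are facets. The edge $a_ib_j$ is long and has degree four. Its link contains the path $a_{i+1},b_{j-1},a_{i-1},b_{j+1}$, and hence also the edge $a_{i+1}b_{j+1}$. Thus $\sigma_{ij}$ is a facet. The other three quadrants are treated in the same way.
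\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erickson}]
Let $P$ be a $4$-polytope with $n$ vertices, and identify the boundary of the simplicial polytope $P'$ with a triangulation of $\partial P$. Fix $R\ge1$. In every facet $F$ of $P$ that is not a simplex, choose two adjacent tetrahedra $\sigma,\sigma'$. By Theorem \ref{thm:local}, $\sigma$ is $R$-flat for all but $o(n^2)$ of these facets.

Suppose that $\sigma$ is $R$-flat. After relabeling, $\sigma=\sigma_{00}$ and $\sigma'=\sigma_{10}$, so $F$ contains $a_0,a_1,a_2$. Say that a triangle of $P'$ \emph{produces} a triple if the triple consists of one vertex of the triangle and the two vertices of its link. The triple $\{a_0,a_1,a_2\}$ is produced by the $2R+1$ triangles $\{a_1,b_j,b_{j+1}\}$. Each of the at most $n^2$ triangles of $P'$ produces three triples, so at most $3n^2/(2R+1)$ triples arise in this way.

Three vertices of $P$ are never collinear, so they lie in at most two common facets. Hence $P$ has at most $6n^2/(2R+1)+o(n^2)$ facets that are not simplices. Since $R$ is arbitrary, the theorem follows.
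\end{proof}

Polyhedral surfaces of genus $\Omega(n\log n)$ can be found in the boundaries of $4$-polytopes \cite{ZieSurf}. Our next result shows that this method cannot reach quadratic genus.

\begin{corollary}
A closed connected surface formed by $2$-faces of a $4$-polytope with $n$ vertices has genus $o(n^2)$.
\end{corollary}

\begin{proof}
Passing to $P'$, we may assume that the surface is triangulated. Each of its triangles shares an edge with three others, so at least a quarter of them are pairwise edge-disjoint. Thus it has $o(n^2)$ triangles, and Euler's formula bounds its genus.
\end{proof}

We now return to relative squeezed balls. For even $m$ with $6\le m\le n$, let $B_m$ be generated by the facets $\{i,i+1,j,j+1\}$ of $C_4(n)$ with $1\le i\le j-2$ and $i+j\in\{m-1,m\}$. It is the difference of the squeezed balls given by $i+j\le m$ and $i+j\le m-2$, and it is a ball by \cite{NZ}. The balls $B_m$ have no facets in common. Replacing each $B_m$ by the cone over its boundary with a new apex $v_m$ gives a simplicial $3$-sphere $\Sigma_n$ with at most $3n/2$ vertices \cite[Lemma 3.1]{NSW}. Counting arguments cannot decide whether a single sphere of this kind is polytopal, but Theorem \ref{thm:main} does.

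\begin{corollary}
For all sufficiently large $n$, the sphere $\Sigma_n$ is not polytopal. In fact, its $2$-skeleton is not a subcomplex of the boundary of any $4$-polytope.
\end{corollary}

\begin{proof}
Let $2\le i\le j-2$ and $i+j=m-1$. The edge $\{i,j\}$ lies in the facet $\{i,i+1,j,j+1\}$ of $B_m$ and in the facet $\{i-1,i,j-1,j\}$ outside $B_m$. It therefore lies on $\partial B_m$, and $\{v_m,i,j\}$ is a face of $\Sigma_n$. These $n^2/8-O(n)$ triangles are pairwise edge-disjoint. If they were faces of a $4$-polytope, they would also be faces of the convex hull of their at most $3n/2$ vertices. For large $n$ this contradicts Theorem \ref{thm:main}.
\end{proof}

We close with a remark on the limits of these results.

\begin{remark}
The examples of \cite{NSW}, together with Proposition \ref{prop:local}, show that none of the bounds in Theorems \ref{thm:main}--\ref{thm:erickson} can be lowered to $o(n^{3/2})$. We do not know the true order of growth. We have also not settled the analog of Theorem \ref{thm:erickson} in even dimensions $d\ge6$.

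Theorem \ref{thm:main} fails in dimension five, although $5$-polytopes also have only $O(n^2)$ faces. In the six-dimensional space of polynomials in $x,y$ of degree at most two, take the cone generated by $(x-i)^2$, $(y-j)^2$, and $(x+y-l)^2$, where $1\le i,j\le m$ and $2\le l\le 2m$. Evaluation at $(i,j)$ supports a face with exactly three generators. The corresponding $5$-polytope has fewer than $4m$ vertices and has $m^2$ pairwise edge-disjoint triangles.
\end{remark}

\appendix

\section{Proof of the lemma on arcs}

\begin{proof}[Proof of Lemma \ref{lem:arcs}]
For (a), the four arcs correspond to edges of the polygon formed by their endpoints. The inner normals of the edges of this polygon are the extreme rays of the dual cone, in the same cyclic order. Evaluation at $z$ therefore changes sign at most twice around them.

For (b), let $x_1$ be the common endpoint of $I_1$ and $I_2$, and let $x_2$ be that of $I_2$ and $I_3$. Write $\ell_i=\ell_{I_i}$. Evaluating at $x_1$ and $x_2$ shows that $\ell_1,\ell_2,\ell_3$ are linearly independent. For a proper subarc $I$ of $I_2$, write
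\[
\ell_I=\alpha_1\ell_1+\alpha_2\ell_2+\alpha_3\ell_3.
\]
Evaluating at $x_1$ and $x_2$ gives $\alpha_3\ge0$ and $\alpha_1\ge0$. One endpoint $y$ of $I$ is interior to $I_2$, so $\ell_I(y)=0$, $\ell_1(y)>0$, $\ell_3(y)>0$, and $\ell_2(y)<0$. Hence $\alpha_2\ge0$, and (b) follows.

Part (c) holds because a chord of a convex polygon separates its two arcs.
\end{proof}

\section{Proofs of the statements from Section 3}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
Apply Theorem \ref{thm:partition} to the vertices of $P_n$ for $t=1,\dots,t_n$, where $t_n\to\infty$ slowly. Order the vertices lexicographically by their classes in these partitions. Let $v_n$ map the $j$th subinterval of $[0,1]$ of length $1/n$ to the $j$th vertex.

The common refinement of the first $t$ partitions divides $[0,1]$ into at most $r_1\cdots r_t$ intervals. Hence all but at most $r_1\cdots r_t$ dyadic intervals of length $2^{-s}$ are mapped into a single class of the $t$th partition. Choose $t=t(s)\to\infty$ so slowly that
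\[
\eta(s)=1/t+r_1\cdots r_t\,2^{-s}\longrightarrow0 .
\]
For fixed $s$ and large $n$, the following holds for every hyperplane: the dyadic intervals of length $2^{-s}$ whose image has points on both open sides have total length at most $\eta(s)$.

Let $\chi_n(x_1,\dots,x_5)$ be the sign of $\det(v_n(x_1),\dots,v_n(x_5))$. It vanishes on a set of measure $O(1/n)$. Resampling one coordinate within its dyadic interval of length $2^{-s}$ changes $\chi_n$ with probability at most $\eta(s)+O(1/n)$. Thus $\chi_n$ is within $10\eta(s)+O(1/n)$, in $L^1$, of its average over dyadic cubes of side $2^{-s}$.

Pass to a subsequence along which all these averages converge. Then $(\chi_n)$ is Cauchy in $L^1$. Along a further subsequence it converges almost everywhere to a function $\chi$ with values $\pm1$. On almost every finite tuple, $\chi_n$ eventually agrees with $\chi$, which gives (L1). For almost every $w$, an interval on which $\chi(w,\cdot)$ takes both signs on sets of positive measure has the same property for $\chi_n(w,\cdot)$ when $n$ is large. This gives (L2).

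Choose one of the given triangles of $P_n$ uniformly at random, order its vertices at random, and choose a uniform preimage of each under $v_n$. Let $\tau_n$ be the resulting law on $[0,1]^3$. The triangles are edge-disjoint, so each two-dimensional marginal of $\tau_n$ has density at most $D=1/(6\delta)$. Pass to a subsequence with a weak limit $\tau$, and let $(a,b,c)$ have law $\tau$. The symmetry and the density bound persist. In particular, boundaries of dyadic boxes are $\tau$-null.

It remains to consider the failure events in (L3) and (L4). For $(\tau_n,\chi_n)$ they have probability $O(1/n)$, by (R3) and Lemma \ref{lem:nine}. Each is determined by a fixed number of signs, and each of these signs involves at most two base points. Let $\chi'$ be a sign function that is constant on the dyadic cubes of some fixed size. By the density bound, replacing $\chi_n$ by $\chi'$ changes the probability of the event by $O(\|\chi_n-\chi'\|_1)$. The same holds for $\chi$ under $\tau$. For $\chi'$, the probability under $\tau_n$ converges to the probability under $\tau$. Letting $n\to\infty$ and then $\chi'\to\chi$ in $L^1$, we conclude that both failure events have probability $0$ for $(\tau,\chi)$.
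\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sample}]
The sample has a fixed number of points, so it suffices to treat each choice of points separately. Set $s_0=0$.

For (S1), let $E$ be the set of pairs $(x,y)$ such that, for almost every $w\in[0,1]^4$, the pair is not a part of the Radon partition of $x,y,w$. By (L3), the density $g$ vanishes almost everywhere outside $E$. The density of a pair consisting of a point of $F_a$ and a point of $F_b$ is obtained from $g$ by averaging none, one, or both variables over dyadic intervals of length at most $2^{-s_1}$. These averages tend to $g$ in $L^1$ as $s_1\to\infty$. So the pair typically lies in $E$, and absolute continuity of the law of the six points gives (S1).

For (S2), we may assume $i<L$. Let $w$ be the four points spanning the hyperplane. Given the base points, each twin of level at most $i$ is uniform on an interval of length at least $2^{-s_i}$. Consider the modified experiment in which $a$, $c$, and the twins of $b$ and $c$ involved in $w$ are drawn independently and uniformly from $[0,1]$, while the twins of $a$ and all companions are drawn as before. The law of $(w,c)$ is at most $D\,2^{4s_i}$ times its law in the modified experiment, where $c$ is independent of $w$.

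By (L2), the probability that $\chi(w,\cdot)$ is not almost everywhere constant on the dyadic interval of length $2^{-s_{i+1}}$ containing $c$ is therefore at most
\[
D\,2^{4s_i}\eta(s_{i+1}).
\]
This tends to $0$ as $s_{i+1}\to\infty$. The interval contains $F_c^{>i}$, and absolute continuity gives (S2).

For (S3), condition on the base points and on the four spanning points. The twin in question is uniform on an interval of length at least $2^{-s_L}$. By (L2), it is separated from its companion with probability at most $2^{s_L}\eta(s_*)$, which tends to $0$ as $s_*\to\infty$.

For (S4), let $K$ be the dyadic interval of length $2^{-s_{i-1}}$ containing $b$. The points of $F_a\cup F_b^{\le i-1}$ are generated from $(a,K)$ by independent randomness. For each of the finitely many values of $K$, the restriction of the law of $(a,c)$ to that value has a density $g_K$. Average each $g_K$ in the variable $c$ over dyadic intervals of length $2^{-s_i}$. As $s_i\to\infty$, the total change in $L^1$ tends to $0$. After averaging, $c$ is uniform on its dyadic interval given $a$, $K$, and that interval. It is then exchangeable with its twins of level $i$, as required.
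\end{proof}

\end{document}
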